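\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{Question}[Thm]{Question}

\newcommand{\Zh}{\mathcal{Z}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Kh}{\mathcal{K}}
\newcommand{\Fh}{\mathcal{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\mathrm{id}}
\numberwithin{equation}{section}

\title{Asymptotically inner flows, the lifting problem and $\Zh$-stability}
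\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare approximately inner flows on separable $C^*$-algebras with asymptotically inner ones, for which the approximating Hamiltonians can be chosen along a continuous path. We show that the two classes coincide on every $\Zh$-stable $C^*$-algebra, and in particular on UHF algebras. They do not coincide in general: we construct an approximately inner flow on a simple unital exact monotracial $C^*$-algebra which is not asymptotically inner. This answers a question of Kishimoto. After tensoring with $\Zh$ this flow becomes asymptotically inner, but its generator is still not a pointwise limit of inner derivations on any core. We also settle the lifting problem for approximately inner flows: they always lift from $\Zh$-stable quotients of separable $C^*$-algebras, but need not lift from arbitrary quotients.
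\end{abstract}

\maketitle

A flow on a separable $C^*$-algebra $A$, that is, a point-norm continuous action $\alpha$ of $\R$, is \emph{approximately inner} if there are self-adjoint elements $h_n \in A$ such that $e^{ith_n}xe^{-ith_n} \to \alpha_t(x)$ for all $x \in A$, uniformly for $t$ in compact sets. This is how the time evolution of a quantum spin system arises from its finite volume Hamiltonians. Powers and Sakai showed that in the unital case it guarantees the existence of ground states, and of KMS states at all temperatures if there is a trace (\cite{PS}). Their conjecture that all flows on UHF algebras are approximately inner was disproved by Matui and Sato (\cite{MS}), following an example of Kishimoto on an AF algebra (\cite{K03}), and flows which are not approximately inner are now known to be plentiful (\cite{EST}). Less is known about how well a flow can be approximated once it is approximately inner.

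The standard examples from spin systems have two stronger properties. The first is that, with $\delta$ denoting the generator of $\alpha$, the set
\[
\mathcal{D} = \{x \in D(\delta) \mid i[h_n,x] \to \delta(x)\}
\]
is a core for $\delta$. The second is that the sequence $(h_n)$ can be replaced by a norm-continuous path $(h(s))_{s \geq 0}$. A flow with the second property is called \emph{asymptotically inner} (\cite{K06}), or continuously approximately inner (\cite{K14}). The first property implies the second, by linear interpolation and the Trotter--Kato theorem. Approximate innerness alone only says that the generators converge in the graph sense, and this is not a convex condition. Bratteli, Kishimoto and Robinson studied the set $\mathcal{D}$ in \cite{BKR}. They showed that on an AF algebra it can be arranged to be dense, which leaves open whether it can be arranged to be a core.

Asymptotic innerness was introduced in connection with the lifting problem. By a theorem of Pedersen, bounded derivations lift from quotients of separable $C^*$-algebras (\cite{Pedersen}), and the problem is whether approximately inner flows lift as well. Kishimoto proved that asymptotically inner flows do (\cite{K06}). In the introduction to \cite{K14} he records both the lifting problem and the question of whether asymptotic innerness is strictly stronger than approximate innerness. We answer both here.

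In Section \ref{sec:Z}, we show that every approximately inner flow on a separable $\Zh$-stable $C^*$-algebra is asymptotically inner, and therefore lifts (Theorem \ref{Thm:Z} and Corollary \ref{Cor:lift}). Here $\Zh$ is the Jiang--Su algebra (\cite{JS}). No compatibility is assumed between the flow and the tensor factor $\Zh$. Instead of averaging two approximating Hamiltonians, we switch between them according to a clock placed in a large matrix algebra. The idea of absorbing time dependence into an auxiliary variable goes back to Howland (\cite{Howland}), and our clock is made from Voiculescu's almost commuting unitaries (\cite{Voiculescu}).

In Section \ref{sec:chains}, we construct a class of approximately inner flows from long chains of energy levels. Such chains were used in \cite[Section 2]{K14} to obstruct approximate innerness. Ours can be folded into a bounded range of energies by Berg's gradual exchange technique (\cite{Berg}), but under a spectral gap assumption the folding cannot be carried out continuously. In Section \ref{sec:simple}, we obtain the spectral gap from free groups. This gives an approximately inner flow on a simple exact $C^*$-algebra which is not asymptotically inner (Theorem \ref{Thm:simple}), and an asymptotically inner flow on a simple $\Zh$-stable $C^*$-algebra for which $\mathcal{D}$ is never a core (Theorem \ref{Thm:core}). The three properties above are thus all distinct. In Section \ref{sec:lifting}, we use property (T) instead, and obtain an approximately inner flow which does not lift (Theorem \ref{Thm:lifting}). These counterexamples depend on non-amenability, and we do not know whether there are nuclear ones.

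The following notation is used throughout. Given a flow $\alpha$ on $A$, a finite set $F \subset A$ and a self-adjoint element $h$, set
\[
\Delta_F(h) = \max_{x \in F} \, \sup_{0 \leq s \leq t \leq 1} \big\| e^{i(t-s)h}\alpha_s(x)e^{-i(t-s)h} - \alpha_t(x) \big\| .
\]
This quantity is continuous in $h$, and it is $2$-Lipschitz in the elements of $F$. Since $\{\alpha_s(x) \mid s \in [0,1]\}$ is compact, a sequence or a path approximates $\alpha$ in the sense above if and only if $\Delta_F$ tends to zero along it for every $F$. Tensor products are minimal. Unless stated otherwise, $A \otimes E$ carries the flow $\alpha \otimes \id$, and we identify $F$ with $F \otimes 1$. For coprime $p$ and $q$, the dimension drop algebra $I_{p,q}$ consists of the functions $f \in C([0,1],M_p \otimes M_q)$ with $f(0) \in M_p \otimes 1$ and $f(1) \in 1 \otimes M_q$. It embeds unitally in $\Zh$ (\cite[Proposition 2.2]{Rordam}).

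\section{Asymptotic innerness and $\Zh$-stability}
\label{sec:Z}

This section is devoted to the proof of Theorem \ref{Thm:Z}. The main step is the following lemma. What matters in it is that the constant $3$ does not depend on $\|h\|$ and $\|k\|$.

\begin{Lemma}
\label{Lemma:clock}
Let $\alpha$ be a flow on a unital $C^*$-algebra $B$, let $F \subset B$ be finite, and let $h,k \in B$ be self-adjoint elements with $\Delta_F(h), \Delta_F(k) < \eps$. Then for every sufficiently large $N$ there are continuous paths $P,X \colon [0,1] \to (M_N)_{\mathrm{sa}}$, with $P(0) = P(1) = X(0) = 0$ and $X(1) = 1$, such that
\[
H(r) = 1 \otimes P(r) + h \otimes 1 + (k-h) \otimes X(r)
\]
satisfies $\Delta_F(H(r)) < 3\eps$ for all $r \in [0,1]$.
\end{Lemma}

\begin{proof}
Choose $\eta > 0$ such that
\[
\eps' = 3\max\{\Delta_F(h),\Delta_F(k)\} + 2\eta \|k-h\| \max_{x \in F}\|x\| < 3\eps .
\]
Write $\T = \R/\Z$. For $\sigma \in [0,1]$, let $\chi_\sigma$ be the $L$-th Fej\'er mean of the indicator function $1_{[0,\sigma]}$ on $\T$. Those indicator functions form a compact subset of $L^1(\T)$, so we can fix $L$ such that $\|\chi_\sigma - 1_{[0,\sigma]}\|_1 \leq \eta$ for all $\sigma$. The function $\chi_\sigma$ is real, and
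\[
\chi_\sigma(q) = \sum_{|l| \leq L} c_l(\sigma)e^{2\pi i l q},
\]
where each $c_l$ is continuous, $c_0(\sigma) = \sigma$, and $c_l(0) = c_l(1) = 0$ for $l \neq 0$.

Let $e_0,\ldots,e_{N-1}$ be the standard basis of $\C^N$, and let $z$ be the cyclic shift $e_j \mapsto e_{j+1}$. For $f \in C(\T)$, let $f_N$ be the diagonal matrix with entries $f(j/N)$. Define $P'e_j = 2\pi j e_j$, and define $P''e_j$ to be $2\pi j e_j$ if $j < N/2$ and $2\pi(j-N)e_j$ otherwise. Fix a continuous function $\psi \colon \T \to [0,1]$ which is $0$ near $0$ and $1$ near $1/2$. Let $r \mapsto (\sigma_r,P(r)) \in C(\T,[0,1]) \times M_N$ be the piecewise linear path whose values at $r = 0,\frac15,\ldots,1$ are
\[
(0,0), \quad (0,P'), \quad (\psi,P'), \quad (\psi,P''), \quad (1,P''), \quad (1,0).
\]
Set
\[
X_l(r) = (c_l \circ \sigma_r)_N \, z^l, \qquad X(r) = \re \sum_{|l| \leq L} X_l(r).
\]
The conditions at the endpoints hold.

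We claim that if $N$ is large enough, then for all $r$ and $l$,
\begin{equation}
\label{eq:eigen}
[P(r),X_l(r)] = 2\pi l X_l(r).
\end{equation}
This is clear for $l = 0$, so assume $l \neq 0$. On the first and last of the five intervals, $X_l(r) = 0$. On the other three, the diagonal entries of $P(r)$ increase by $2\pi$ at each step around the circle, except at the point $0 \in \T$ on the second interval, at $0$ and $1/2$ on the third, and at $1/2$ on the fourth. In each case, $\sigma_r$ is constantly $0$ or constantly $1$ on a fixed neighborhood of each exceptional point, so $c_l \circ \sigma_r$ vanishes there. This proves \eqref{eq:eigen}.

It follows that the unitaries $U_N(t) = e^{itH}(1 \otimes e^{-itP}) \in C([0,1],B \otimes M_N)$ satisfy $U_N(0) = 1$ and $U_N'(t) = iU_N(t)V_N(t)$, where
\[
V_N(t) = h \otimes 1 + (k-h) \otimes \re \sum_{|l| \leq L} e^{2\pi i l t}X_l .
\]
Moreover, $\Ad U_N(t)$ and $\Ad e^{itH}$ agree on $B \otimes 1$.

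For $f \in C(\T)$ we have $\|[f_N,z]\| \to 0$ as $N \to \infty$. Therefore there is a unital homomorphism
\[
\Phi \colon C([0,1] \times \T \times \T,B) \to \prod_N C([0,1],B \otimes M_N) \Big/ \bigoplus_N C([0,1],B \otimes M_N)
\]
which, in the coordinates $(r,y,q)$, is the obvious map on $B$-valued functions of $r$, sends a scalar function $f(y)$ to the class of $(f_N)_N$, and sends $e^{2\pi i q}$ to the class of the sequence of cyclic shifts. The class of $(V_N(t))_N$ is $\Phi(v_t)$, where
\[
v_t(r,y,q) = h + \chi_{\sigma_r(y)}(q+t)(k-h).
\]
Let $u_t$ be the solution of $u_t' = iu_tv_t$ with $u_0 = 1$. The functions $V_N$ are uniformly bounded and equicontinuous, so comparing Dyson series shows that the class of $(U_N(t))_N$ is $\Phi(u_t)$.

Fix a point $(r,y,q)$, and let $0 \leq s \leq t \leq 1$. Replacing $\chi_{\sigma_r(y)}$ by $1_{[0,\sigma_r(y)]}$ in the differential equation changes $u_{t-s}(r,y,q)$ by at most $\eta\|k-h\|$, by Duhamel's formula. The new coefficient takes only the values $h$ and $k$, and jumps at most twice during the time interval $(0,1)$. The new solution at time $t-s$ is therefore of the form
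\[
e^{i\tau_1b_1}e^{i\tau_2b_2}e^{i\tau_3b_3}, \qquad b_j \in \{h,k\}, \quad \tau_j \geq 0, \quad \tau_1+\tau_2+\tau_3 = t-s.
\]
Applying the definition of $\Delta_F$ three times, we get $\|u_{t-s}\alpha_s(x)u_{t-s}^* - \alpha_t(x)\| \leq \eps'$ for $x \in F$. Applying $\Phi$ gives
\[
\limsup_{N \to \infty} \|U_N(t-s)(\alpha_s(x) \otimes 1)U_N(t-s)^* - \alpha_t(x) \otimes 1\| \leq \eps'.
\]
The norms on the left are equicontinuous functions of $(s,t)$. Hence, for large $N$, they are less than $3\eps$ for all $s$ and $t$ simultaneously.
\end{proof}

Applying the lemma twice lets us replace the matrix algebra by $\Zh$.

\begin{Prop}
\label{Prop:path}
Let $\alpha$ be a flow on a $C^*$-algebra $A$, let $F \subset A$ be finite, and let $h,k \in A$ be self-adjoint elements with $\Delta_F(h),\Delta_F(k) < \eps$. Then $h \otimes 1$ and $k \otimes 1$ are connected by a path of self-adjoint elements of $A \otimes \Zh$ along which $\Delta_F < 9\eps$.
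\end{Prop}

\begin{proof}
We first work in the unitization $A^+$. Choose large coprime numbers $p$ and $q$. Lemma \ref{Lemma:clock} gives paths $H^p(s) \in A^+ \otimes M_p$ and $H^q(s) \in A^+ \otimes M_q$ from $h \otimes 1$ to $k \otimes 1$ along which $\Delta_F < 3\eps$. View $H^p$ and $H^q$ as elements of $B = C([0,1],A^+ \otimes M_p \otimes M_q)$, and apply the lemma to them, with $N$ a large power of $p$. We obtain elements
\[
G(s,r) = 1 \otimes P(r) + H^p(s) \otimes 1 + (H^q(s) - H^p(s)) \otimes X(r)
\]
of $A^+ \otimes M_p \otimes M_q \otimes M_N$ with $\Delta_F(G(s,r)) < 9\eps$. Since $G(s,0) = H^p(s) \otimes 1$ and $G(s,1) = H^q(s) \otimes 1$, the formula $G(s) = G(s,\cdot)$ defines a path in $A^+ \otimes I_{pN,q} \subset A^+ \otimes \Zh$. Its endpoints are $h \otimes 1 + 1 \otimes P$ and $k \otimes 1 + 1 \otimes P$, with $P$ regarded as an element of $I_{pN,q}$. Scaling $P$ to zero at both ends does not change $\Delta_F$. We may thus assume that $G$ runs from $h \otimes 1$ to $k \otimes 1$.

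Let $(e_j)$ be an approximate unit for $A$, and set $G_j(s) = (e_j \otimes 1)G(s)(e_j \otimes 1)$. Then $G_j(s) \to G(s)$ boundedly and strictly in $M(A \otimes \Zh)$, uniformly in $s$. The same holds for the exponentials, so $\Delta_F(G_j(s)) \to \Delta_F(G(s))$ uniformly in $s$. The endpoints of $G_j$ converge in norm to $h \otimes 1$ and $k \otimes 1$. For large $j$, adding two short line segments to $G_j$ gives the desired path.
\end{proof}

\begin{Thm}
\label{Thm:Z}
Let $A$ be a separable $\Zh$-stable $C^*$-algebra. Then every approximately inner flow on $A$ is asymptotically inner.
\end{Thm}

\begin{proof}
By \cite[Theorem 2.2 and Remark 2.7]{TW}, there are isomorphisms $\varphi_j \colon A \otimes \Zh \to A$ with $\varphi_j(x \otimes 1) \to x$ for all $x \in A$. The convergence is uniform on compact sets. Given $F$, $h$, $k$ and $\eps$ as in Proposition \ref{Prop:path}, apply $\varphi_j$, for large $j$, to the path constructed there, and add two short line segments. This gives a self-adjoint path in $A$ from $h$ to $k$ along which $\Delta_F < 9\eps$.

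Now let $F_1 \subset F_2 \subset \cdots$ be finite sets with dense union in $A$, and choose self-adjoint elements $h_n$ with $\Delta_{F_n}(h_n) < 1/n$. Connect $h_n$ to $h_{n+1}$ by a path along which $\Delta_{F_n} < 9/n$, and concatenate those paths.
\end{proof}

The theorem applies, for instance, to UHF algebras and to all infinite dimensional simple unital AF algebras (\cite{JS}). Kishimoto's lifting theorem (\cite{K06}; see also \cite[Section 1]{K14}) states that if $E$ is separable and $I$ is an ideal in $E$, then any asymptotically inner flow on $E/I$ is induced by a flow on $E$. We therefore obtain the following.

\begin{Cor}
\label{Cor:lift}
Let $E$ be a separable $C^*$-algebra, and let $I$ be an ideal such that $E/I$ is $\Zh$-stable. Then every approximately inner flow on $E/I$ is induced by a flow on $E$.
\end{Cor}

\begin{Rmk}
In \cite{K14}, the time evolution of a translation invariant spin chain is extended to the crossed product of $\bigotimes_{\Z} M_k$ by the shift. The extension is shown there to be approximately inner, and to be asymptotically inner when there is no interaction. The shift has the Rokhlin property (\cite{K96}), so the crossed product is $\Zh$-stable (\cite{HW}). By Theorem \ref{Thm:Z}, those flows are asymptotically inner in the interacting case as well.
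\end{Rmk}

\section{Folded chains and spectral gap}
\label{sec:chains}

We now describe the construction which underlies all of our counterexamples, and prove two rigidity statements for it.

Define finite linear graphs $V_0,V_1,\ldots$ as follows. The graph $V_0$ consists of two vertices joined by an edge, which we call \emph{rising}. For $m \geq 1$, the graph $V_m$ is the concatenation
\begin{equation}
\label{eq:block}
B', \quad p_0,p_1,\ldots,p_m, \quad B'', \quad q_m,\ldots,q_1,q_0, \quad * ,
\end{equation}
where $B'$ and $B''$ are copies of $V_{m-1}$, and $p_j$, $q_j$ and $*$ are new vertices. All of the new edges are called \emph{flat}. The \emph{height} $K(v)$ of a vertex $v$ is the number of rising edges preceding it, so the height on $V_m$ runs from $0$ to $2^m$.

The $2^{n-m}$ copies of $V_m$ which occur in the construction of $V_n$ are the \emph{blocks} of level $m$. We denote the first and last vertices of a block $B$ by $B_-$ and $B_+$, and we use the notation of \eqref{eq:block} for its parts. Let $\Lambda_n$ be the partition of $V_n$ into the pairs $\{p_j,q_j\}$, coming from all blocks, and singletons. We write $[v]$ for the class of $v$. The endpoints of every block are singletons.

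Let $M_{V_n} = B(\ell^2(V_n))$, with standard basis $(\xi_v)$ and matrix units $e_{v,v'}$. Writing $v+1$ for the successor of $v$, set
\[
K_n = \sum_v K(v)e_{v,v}, \qquad a_n = \sum_{\text{rising}} e_{v+1,v}, \qquad c_n = \sum_{\text{flat}} (e_{v+1,v} + e_{v,v+1}),
\]
where the last two sums run over the edges $\{v,v+1\}$ of the indicated type. Then $[K_n,a_n] = a_n$ and $[K_n,c_n] = 0$.

Suppose we are given a finitely generated group $\Gamma$, unital $C^*$-algebras $D_n$, and unitary representations $\rho_\lambda \colon \Gamma \to U(D_n)$ for $\lambda \in \Lambda_n$. We think of those representations as labels on the vertices. In $\prod_{n \geq 0} M_{V_n} \otimes D_n$, consider the elements
\[
a = (a_n \otimes 1)_n, \qquad c = (c_n \otimes 1)_n, \qquad u_g = \Big( \sum_{v \in V_n} e_{v,v} \otimes \rho_{[v]}(g) \Big)_n \quad (g \in \Gamma).
\]
For $x \in M_{V_m}$ and $n \geq m$, let $x^{(n)} \in M_{V_n}$ act as $x$ on each block of level $m$, and as zero on the remaining vertices. Let $\Fh_m$ be the finite dimensional algebra of all sequences $(x_n \otimes 1)_n$ with $x_n = x_m^{(n)}$ for $n \geq m$. Note that $a \in \Fh_0$. Finally, let $D'$ be a separable subalgebra of $\prod_n 1 \otimes D_n$, and set
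\begin{equation}
\label{eq:A0}
A_0 = C^*\big( c,\ \{u_g\}_{g \in \Gamma},\ D',\ \Fh_0,\Fh_1,\ldots \big), \qquad \beta_t = \prod_n \Ad (e^{itK_n} \otimes 1).
\end{equation}
We write $\pi_n \colon A_0 \to M_{V_n} \otimes D_n$ for the coordinate maps.

\begin{Lemma}
\label{Lemma:AI}
The formula \eqref{eq:A0} defines a $2\pi$-periodic approximately inner flow $\beta$ on the separable unital $C^*$-algebra $A_0$.
\end{Lemma}

\begin{proof}
The automorphisms $\beta_t$ fix $c$, $u_g$ and $D'$, and they restrict to a flow on each $\Fh_m$. Thus $\beta$ is a flow on $A_0$, and it is periodic because heights are integers.

For $m \geq 1$, define $k_m \in M_{V_m}$ as follows. On each of $B'$ and $B''$ it is $K_{m-1}$, and on the vertex $*$ it is $0$. On the span of $\xi_{p_j}$ and $\xi_{q_j}$ it is $2^{m-1}f_j$, where $f_j$ is the projection onto
\[
\cos(\pi j/2m)\,\xi_{p_j} + \sin(\pi j/2m)\,\xi_{q_j}.
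\]
Let $h_m \in \Fh_m$ have components $K_n \otimes 1$ for $n < m$ and $k_m^{(n)} \otimes 1$ for $n \geq m$. Then $h_m$ commutes with $D'$. It commutes with each $u_g$, because $p_j$ and $q_j$ have the same label. On each block of level $m-1$, the operators $k_m^{(n)}$ and $K_n$ differ by a scalar, so $\Ad e^{ith_m} = \beta_t$ on $\Fh_l$ for all $l < m$.

It remains to consider $c$. In a block $B$ of level $m$, the vertices $B'_+$, $p_0$, $B''_+$ and $q_m$ give eigenvectors of $k_m^{(n)}$ with eigenvalue $2^{m-1}$. The vertices $B_-$, $p_m$, $B''_-$, $q_0$ and $B_+$ give eigenvectors with eigenvalue $0$, as do all vertices outside those blocks. So every flat edge joins two eigenvectors with the same eigenvalue, except for the edges $\{p_j,p_{j+1}\}$ and $\{q_j,q_{j+1}\}$ in blocks of level $m$. The exceptional edges contribute $s + s^*$ to $c_n$, where $s$ is the partial isometry which maps $(\xi_{p_j},\xi_{q_j})$ to $(\xi_{p_{j+1}},\xi_{q_{j+1}})$. Viewed as $2 \times 2$ matrices, the projections satisfy $\|f_{j+1} - f_j\| \leq \pi/2m$. Hence $\|[e^{ith_m},c]\| \leq 2\pi/m$ for all $t$. Thus $\Ad e^{ith_m} \to \beta_t$ on a generating set, uniformly in $t$.
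\end{proof}

The Hamiltonian $k_m$ attaches $B''$ upside down. We shall see that if the labels can be told apart uniformly, then no path of approximating Hamiltonians can turn a block over. It is convenient to formulate this for operators on a Hilbert space.

\begin{Def}
\label{Def:model}
Let $\gamma > 0$. A \emph{model of $V_n$ with gap $\gamma$} consists of Hilbert spaces $\Kh \neq 0$ and $\Hh \supseteq \ell^2(V_n) \otimes \Kh$, together with the following bounded operators on $\Hh$:
\begin{enumerate}
\item operators $a$ and $c$ of norm at most $2$, whose compressions to $\ell^2(V_n) \otimes \Kh$ are $a_n \otimes 1$ and $c_n \otimes 1$;
\item for each $\lambda \in \Lambda_n$, a self-adjoint operator $T_\lambda$ which is the identity on $\ell^2(\lambda) \otimes \Kh$, and is at most $1-\gamma$ on its orthogonal complement.
\end{enumerate}
An \emph{$\eps$-perturbation} of the model is a tuple $y = (a',c',(T'_\lambda)_\lambda)$, with $T'_\lambda$ self-adjoint, each of whose entries is within $\eps$ of the corresponding operator. A bounded self-adjoint operator $H$ is \emph{$\eps$-compatible} with $y$ if
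\[
\|[H,a'] - a'\| \leq \eps, \qquad \|[H,c']\| \leq \eps, \qquad \|[H,T'_\lambda]\| \leq \eps \quad (\lambda \in \Lambda_n).
\]
\end{Def}

We write $J_v \colon \Kh \to \Hh$ for the isometry onto $\xi_v \otimes \Kh$. For the rest of this section, $O(x)$ denotes a number or an operator of norm at most $Cx$, where $C$ depends only on $\gamma$. In particular, $C$ depends neither on $n$ nor on $\|H\|$. We take $\eps$ to be sufficiently small, again depending only on $\gamma$.

The next lemma is standard, and we include its short proof.

\begin{Lemma}
\label{Lemma:sylvester}
\begin{enumerate}
\item Let $Y$ be a bounded self-adjoint operator with no spectrum in $(\mu,\mu+g)$, where $g>0$, and let $Q$ be its spectral projection for $[\mu+g,\infty)$. Then $\|[H,Q]\| \leq \|[H,Y]\|/g$ for every bounded operator $H$.
\item Let $Z$ be invertible with $\|Z^{-1}\| \leq 2$, and let $U$ be the unitary in its polar decomposition. Then $\|H'U - UH\| \leq 2\|H'Z - ZH\|$ for all bounded self-adjoint $H$ and $H'$.
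\end{enumerate}
\end{Lemma}

\begin{proof}
For (1), we have
\[
QH(1-Q) = \int_0^\infty e^{-sY}Q[Y,H](1-Q)e^{sY}\,ds,
\]
and the integrand has norm at most $e^{-sg}\|[H,Y]\|$. The same bound holds for $(1-Q)HQ$, and $\|[H,Q]\|$ is the larger of the norms of those two corners. For (2), apply (1) to $H' \oplus H$, with $Y = \left(\begin{smallmatrix} 0 & Z \\ Z^* & 0 \end{smallmatrix}\right)$, $Q = \frac12\left(\begin{smallmatrix} 1 & U \\ U^* & 1 \end{smallmatrix}\right)$ and $g = 1$.
\end{proof}

\begin{Lemma}
\label{Lemma:local-energy}
Let $y$ be an $\eps$-perturbation of a model with gap $\gamma$. There are isometries $W_v \colon \Kh \to \Hh$, indexed by the singletons $v$ and depending continuously on $y$, and unitaries $U_B$, indexed by the blocks, with the following property. If $H$ is any operator which is $\eps$-compatible with $y$, and $H_v = W_v^*HW_v$, then:
\begin{enumerate}
\item $W_v = J_v + O(\eps)$ and $HW_v = W_vH_v + O(\eps)$;
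\item if $B$ has level $0$, then $H_{B_+}U_B = U_B(H_{B_-} + 1) + O(\eps)$;
\item if $B$ has level $m \geq 1$, then $U_B$ acts on $\Kh \oplus \Kh$, and
\[
(H_{B''_-} \oplus H_{B''_+})U_B = U_B(H_{B'_+} \oplus H_{B_+}) + O(m\eps).
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $J_\lambda$ be the inclusion of $\ell^2(\lambda) \otimes \Kh$ in $\Hh$. The operator $T'_\lambda$ has no spectrum in $(1-\gamma+\eps,1-\eps)$. Let $Q_\lambda$ be its spectral projection for $[1-\eps,\infty)$. Lemma \ref{Lemma:sylvester}(1) gives $[H,Q_\lambda] = O(\eps)$. Applied to $T'_\lambda \oplus T_\lambda$ and the flip, it also gives $Q_\lambda = J_\lambda J_\lambda^* + O(\eps)$. Hence
\[
W_\lambda = Q_\lambda J_\lambda(J_\lambda^*Q_\lambda J_\lambda)^{-1/2}
\]
is an isometry onto $Q_\lambda\Hh$, which depends continuously on $y$, and $W_\lambda = J_\lambda + O(\eps)$. With $H_\lambda = W_\lambda^*HW_\lambda$, we have
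\[
HW_\lambda - W_\lambda H_\lambda = (1-Q_\lambda)HQ_\lambda W_\lambda = O(\eps).
\]
In the case of singletons, this is (1).

If $B$ has level $0$, then $Z = W_{B_+}^*a'W_{B_-}$ satisfies $Z = 1 + O(\eps)$ and
\[
H_{B_+}Z - Z(H_{B_-} + 1) = W_{B_+}^*([H,a'] - a')W_{B_-} + O(\eps) = O(\eps).
\]
Let $U_B$ be the unitary part of $Z$. Then (2) follows from Lemma \ref{Lemma:sylvester}(2).

If $B$ has level $m \geq 1$, consider the list of ordered pairs
\[
(B'_+,B_+), \quad (p_0,q_0), \quad \ldots, \quad (p_m,q_m), \quad (B''_-,B''_+).
\]
For each pair $X$ in the list we have an operator $W_X \colon \Kh \oplus \Kh \to \Hh$ and a self-adjoint operator $H_X$ with $HW_X = W_XH_X + O(\eps)$. For the pairs $(p_j,q_j)$, those were defined above. For the first and last pairs, $X = (v,v')$, we take the row $W_X = (W_v \ \, W_{v'})$ and $H_X = H_v \oplus H_{v'}$. If $X'$ follows $X$ in the list, then flat edges join the first entries of $X$ and $X'$ to each other and the second entries to each other, and there are no other edges between $X$ and $X'$. So $Z = W_{X'}^*c'W_X$ satisfies $Z = 1 + O(\eps)$ and
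\[
H_{X'}Z - ZH_X = W_{X'}^*[H,c']W_X + O(\eps) = O(\eps).
\]
By Lemma \ref{Lemma:sylvester}(2), the same estimate holds for the unitary part of $Z$. Let $U_B$ be the product of those $m+2$ unitaries. It depends only on $y$, and it satisfies (3).
\end{proof}

The error in (3) is linear in $m$, whereas the heights involved are exponential in $m$. We use this through the following recursion. Given $\kappa > 0$, set $\kappa_0 = \kappa$ and $\kappa_m = 2\kappa_{m-1} + m\kappa$. Then
\begin{equation}
\label{eq:recursion}
\kappa_m = 2^m\kappa\Big(1 + \sum_{j=1}^m j2^{-j}\Big) < 2^{m-1} \qquad \text{whenever } \kappa \leq 1/6 .
\end{equation}

\begin{Prop}
\label{Prop:rigid-path}
For every $\gamma > 0$ there is $\eps > 0$ with the following property. Consider a model of $V_n$ with gap $\gamma$ and with $\Kh = \C$. Let $(H(r))_{r \in [0,1]}$ be a norm-continuous path of bounded self-adjoint operators on $\Hh$, and suppose that:
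\begin{enumerate}
\item for all $r,t \in [0,1]$ we have $\|e^{itH(r)}xe^{-itH(r)} - e^{itd}x\| \leq \eps$, whenever $(x,d)$ is $(a,1)$, $(c,0)$ or $(T_\lambda,0)$;
\item for each block $B$, of level $m$, there is a contraction $x$ such that $x\xi_{B_-} = \xi_{B_+}$ and $\|e^{itH(0)}xe^{-itH(0)} - e^{it2^m}x\| \leq \eps$ for all $t \in [0,1]$.
\end{enumerate}
Let $\xi_-$ and $\xi_+$ be the basis vectors at the first and last vertices of $V_n$. Then there are real numbers $\mu_\pm$ with $|\mu_\pm| \leq \|H(1)\|$ and $\mu_+ - \mu_- \geq 2^{n-1}$, such that
\[
\|e^{itH(1)}\xi_\pm - e^{it\mu_\pm}\xi_\pm\| \leq 1/10 \qquad (|t| \leq 1).
\]
In particular, $\|H(1)\| \geq 2^{n-2}$.
\end{Prop}

\begin{proof}
For $(x,d)$ as in (1), set $x' = \int_0^1 e^{-itd}e^{itH(r)}xe^{-itH(r)}\,dt$. Then $\|x' - x\| \leq \eps$, and
\[
i([H(r),x'] - dx') = e^{-id}e^{iH(r)}xe^{-iH(r)} - x.
\]
We thus get a continuous path $y(r)$ of $\eps$-perturbations, with $H(r)$ being $\eps$-compatible with $y(r)$. Lemma \ref{Lemma:local-energy} provides continuous real functions $H_v(r)$, bounded in absolute value by $\|H(r)\|$. By part (1) of that lemma,
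\begin{equation}
\label{eq:approx-eigen}
e^{itH(r)}\xi_v = e^{itH_v(r)}\xi_v + O(\eps) \qquad (|t| \leq 1).
\end{equation}

For a block $B$ of level $m$, set $G_B = H_{B_+} - H_{B_-}$. Pairing hypothesis (2) with $\xi_{B_-}$ and $\xi_{B_+}$ gives $e^{itG_B(0)} = e^{it2^m} + O(\eps)$ for all $t \in [0,1]$. Therefore
\begin{equation}
\label{eq:initial}
G_B(0) = 2^m + O(\eps).
\end{equation}
Since $B_- = B'_-$, we have $H_{B_+} - H_{B'_+} = G_B - G_{B'}$. Compare the distances between the two eigenvalues of the diagonal matrices in Lemma \ref{Lemma:local-energy}(3), and use Lemma \ref{Lemma:local-energy}(2) at level $0$. We find $\kappa = O(\eps)$ such that, for all $r$,
\begin{equation}
\label{eq:gain}
|G_B - 1| \leq \kappa \quad \text{if } m = 0, \qquad \big|\, |G_B - G_{B'}| - |G_{B''}| \,\big| \leq m\kappa \quad \text{if } m \geq 1.
\end{equation}
We may assume that $\kappa \leq 1/6$.

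We show by induction on $m$ that $|G_B(r) - 2^m| \leq \kappa_m$ for all $r$. The case $m = 0$ is part of \eqref{eq:gain}. For $m \geq 1$, the induction hypothesis and \eqref{eq:recursion} give
\[
G_{B''}(r) \geq 2^{m-1} - \kappa_{m-1} > m\kappa .
\]
By \eqref{eq:gain}, the continuous function $G_B - G_{B'}$ never vanishes. By \eqref{eq:initial} it is positive at $r = 0$, so it is positive everywhere. Now \eqref{eq:gain} reads $|G_B - G_{B'} - G_{B''}| \leq m\kappa$, which completes the induction.

Take $B = V_n$ and $\mu_\pm = H_{B_\pm}(1)$. The conclusion follows from \eqref{eq:recursion} and \eqref{eq:approx-eigen}.
\end{proof}

In view of Theorem \ref{Thm:Z}, one cannot expect this to hold for arbitrary $\Kh$. The next statement does allow arbitrary $\Kh$.

\begin{Prop}
\label{Prop:rigid-core}
For every $\gamma > 0$ there is $\eps > 0$ with the following property. Let $y$ be an $\eps$-perturbation of a model of $V_n$ with gap $\gamma$. Suppose that $H$ and $L$ are both $\eps$-compatible with $y$, and that $LJ_v = K(v)J_v$ for all $v \in V_n$. Then $\|H\| \geq 2^{n-2}$.
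\end{Prop}

\begin{proof}
We apply Lemma \ref{Lemma:local-energy} to both $H$ and $L$. We have
\[
J_v^*W_v(K(v) - L_v) = J_v^*(LW_v - W_vL_v) = O(\eps),
\]
and $J_v^*W_v = 1 + O(\eps)$, so $L_v = K(v) + O(\eps)$.

Let $B$ be a block of level $m \geq 1$. Then $K(B''_-) = K(B'_+)$ and $K(B''_+) = K(B_+) = K(B'_+) + 2^{m-1}$. So part (3) of the lemma, applied to $L$, gives $[U_B, 0 \oplus 2^{m-1}] = O(m\eps)$. The off-diagonal entries of the unitary $U_B$ are therefore $O(\eps)$, and its diagonal entries have inverses of norm at most $2$.

Let $\mu(v)$ be the maximum of the spectrum of $H_v$. Take the diagonal entries in part (3) of the lemma, now applied to $H$, and use Lemma \ref{Lemma:sylvester}(2). This gives
\[
\mu(B''_-) = \mu(B'_+) + O(m\eps), \qquad \mu(B''_+) = \mu(B_+) + O(m\eps).
\]
Hence the numbers $G_B = \mu(B_+) - \mu(B_-)$ satisfy $G_B = G_{B'} + G_{B''} + O(m\eps)$. At level $0$, part (2) of the lemma gives $G_B = 1 + O(\eps)$. By induction and \eqref{eq:recursion}, we get $2\|H\| \geq G_{V_n} \geq 2^{n-1}$.
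\end{proof}

\section{Counterexamples on simple $C^*$-algebras}
\label{sec:simple}

In this section, $\Gamma$ is the free group on a set $S$ with two elements. Let $\F'$ be a free group of countably infinite rank. Let $\F$ be the free product of $\F'$ with copies $\Gamma_\lambda$ of $\Gamma$, one for each $\lambda \in \bigsqcup_n \Lambda_n$. Set $D = C^*_r(\F)$ and $D' = C^*_r(\F') \subset D$, and fix an isomorphism $\theta \colon D \to D'$. Recall that $D'$ is simple and has a unique tracial state (\cite{Powers}). We form $(A_0,\beta)$ as in \eqref{eq:A0}, with $D_n = D$, with $\rho_\lambda$ the identification of $\Gamma$ with $\Gamma_\lambda$, and with $D'$ embedded as constant sequences.

We pass to a simple algebra by a variant of the constructions of Goodearl and Dadarlat (\cite{Goodearl,Dadarlat}). The role of $\theta$ is to keep the labels $\Gamma_\lambda$ out of the new summands. Define
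\[
\varphi_n \colon A_0 \to M_{1+|V_n|}(A_0), \qquad \varphi_n(x) = x \oplus (\id \otimes \theta)(\pi_n(x)).
\]
This map intertwines $\beta_t$ with $\Ad e^{it(0 \oplus K_n)} \otimes \beta_t$. Choose a sequence $n_0,n_1,\ldots$ in which every non-negative integer occurs infinitely often. Set $N_0 = 1$ and $L_0 = 0$, and recursively
\[
N_{l+1} = N_l(1+|V_{n_l}|), \qquad L_{l+1} = L_l \otimes 1 + 1 \otimes (0 \oplus K_{n_l}) \in M_{N_{l+1}}.
\]
Let $A$ be the inductive limit of the algebras $A_l = M_{N_l} \otimes A_0$, with connecting maps $\id \otimes \varphi_{n_l}$. The flows $\Ad e^{itL_l} \otimes \beta_t$ on $A_l$ are compatible, and define a $2\pi$-periodic flow $\alpha$ on $A$. Each of them is approximately inner by Lemma \ref{Lemma:AI}, and therefore so is $\alpha$. By induction, for $l' > l$ the connecting map $A_l \to A_{l'}$ has the form
\begin{equation}
\label{eq:connecting}
x \mapsto x \oplus x', \qquad \text{where } x' \text{ is a matrix with entries in } D'.
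\end{equation}

\begin{Lemma}
\label{Lemma:simple}
The separable unital $C^*$-algebra $A$ is simple and exact, and has a unique tracial state.
\end{Lemma}

\begin{proof}
Let $x \in A_l$ be nonzero. Some matrix entry of $x$ has nonzero image under some $\pi_n$. If $l' \geq l$ and $n_{l'} = n$, then the image of $x$ in $A_{l'+1}$ has a nonzero entry in $D'$. Since $D'$ is a simple unital subalgebra of $A_0$, this image is full. Hence $A$ is simple.

Each $A_l$ has a tracial state, so $A$ has one. Any two tracial states agree on $M_{N_{l'}}(D')$. By \eqref{eq:connecting}, their values at $x \in A_l$ differ by at most $2\|x\|N_l/N_{l'}$, which tends to zero as $l' \to \infty$.

Exactness passes to subalgebras, quotients, inductive limits and crossed products by $\Z$ (see \cite{BO}). In particular, it suffices to show that $A_0$ is exact. Concatenate the sets $V_n$, and identify their union with $\N \subset \Z$. Assign classes $[v]$ to the remaining integers arbitrarily, so that each $u_g$ extends to an element of $\ell^\infty(\Z,D)$. Let $E_j \subset \ell^\infty(\Z,D)$ be generated by $\ell^\infty(\Z)$, by $D'$, and by the translates of the elements $u_g$ by at most $j$ steps. Partition $\Z$ into finitely many sets, according to which of $[v-j],\ldots,[v+j]$ coincide. Over each of those sets, $D'$ and the translates generate a copy of the reduced $C^*$-algebra of a free group. So $E_j$ is a quotient of a finite direct sum of algebras of the form $\ell^\infty(\Z) \otimes C^*_r(\F')$, and is exact. The closure $E$ of $\bigcup_j E_j$ is then exact and translation invariant. The element $c$ and the elements of $\Fh_m$ are scalar band matrices. Therefore $A_0$ is contained in the algebra generated by $E$ and the bilateral shift on $\ell^2(\Z) \otimes \ell^2(\F)$, which is a quotient of $E \rtimes \Z$.
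\end{proof}

Fix $l$ and $n$. Let $\Pi$ be the representation $\id \otimes \pi_n$ of $A_l$ on
\[
\Hh = \C^{N_l} \otimes \ell^2(V_n) \otimes \ell^2(\F),
\]
where $D$ acts by the left regular representation. It commutes with the right regular representation $R$ of $\F$. Identify $\xi_v$ with the tensor product of the first basis vector of $\C^{N_l}$, the vector $\xi_v$, and the basis vector at the identity of $\F$. The operator $L = L_l \otimes 1 \otimes 1 + 1 \otimes K_n \otimes 1$ implements $\alpha$ in this representation, and $L\xi_v = K(v)\xi_v$. Viewing $A_0$ as a subalgebra of $A_l$ via the connecting map, set
\begin{equation}
\label{eq:T}
T_\lambda = \frac12 \re \sum_{g \in S} \Pi(u_g)R(\rho_\lambda(g)) \qquad (\lambda \in \Lambda_n).
\end{equation}

\begin{Lemma}
\label{Lemma:gap}
The operators $\Pi(a)$, $\Pi(c)$ and $T_\lambda$ form a model of $V_n$ with $\Kh = \C$ and with gap $\gamma = 1 - \sqrt3/2$.
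\end{Lemma}

\begin{proof}
The first condition in Definition \ref{Def:model} follows from \eqref{eq:connecting}. For the second, consider the unitary representation $g \mapsto \Pi(u_g)R(\rho_\lambda(g))$ of $\Gamma$. It fixes $\xi_v$ for $v \in \lambda$. By Kesten's theorem (\cite{Kesten}), the element $\frac12\re\sum_{g \in S} g$ has norm $\sqrt3/2$ in $C^*_r(\Gamma)$. It therefore suffices to show that, on the orthogonal complement of those vectors, the representation is weakly contained in the regular representation.

By \eqref{eq:connecting}, the representation is a direct sum of one copy of $\ell^2(\F)$ for each $v \in V_n$, and of a summand on which each $\Pi(u_g)$ is a matrix over $D'$. On the copy indexed by $v \in \lambda$, it is the conjugation representation of $\Gamma_\lambda$. The stabilizer of any nontrivial element of $\F$ is cyclic, hence amenable, which gives the claim in this case. On all of the other summands, $\Pi(u_g)$ is a matrix over $C^*_r(\ker\phi)$, where $\phi \colon \F \to \Gamma_\lambda$ is the retraction which kills the other free factors. Decompose $\ell^2(\F)$ according to the cosets of $\ker\phi$. The operators $\Pi(u_g)$ preserve the resulting subspaces, and $R(\Gamma_\lambda)$ permutes them freely. So on those summands the representation is a multiple of the regular one.
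\end{proof}

Set $F_0 = \{a,c\} \cup \{u_g \mid g \in S\} \subset A$. For $x \in F_0$ we have $\alpha_t(x) = e^{itd_x}x$, where $d_a = 1$ and $d_x = 0$ otherwise.

\begin{Thm}
\label{Thm:simple}
There exist a simple separable unital exact $C^*$-algebra $A$ with a unique tracial state, and a periodic flow on $A$ which is approximately inner but not asymptotically inner.
\end{Thm}

\begin{proof}
We use the flow $\alpha$ constructed above. Let $\eps$ be given by Proposition \ref{Prop:rigid-path} for $\gamma = 1 - \sqrt3/2$. Suppose that $(h(s))_{s \geq 0}$ is a continuous path which approximates $\alpha$. Choose $s_0$ such that $\Delta_{F_0}(h(s)) < \eps$ for all $s \geq s_0$, and then choose $n$ with $2^{n-2} > \|h(s_0)\|$.

For each block $B$ in $V_n$, let $x_B \in \Fh_n$ have component $e_{B_+,B_-} \otimes 1$ at $n$, and component zero at all smaller indices. Then $\alpha_t(x_B) = e^{it2^m}x_B$, where $m$ is the level of $B$. Let $F_1$ be the set of those elements, and choose $s_1 > s_0$ with $\Delta_{F_1}(h(s_1)) < \eps$. All of the inequalities are strict, so after a small perturbation we may assume that $h([s_0,s_1]) \subset A_l$ for some $l$.

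Let $\Pi$ be the representation associated to $l$ and $n$, and let $H(r)$ be the path $\Pi(h(s))$, traversed from $s_1$ back to $s_0$. Each $H(r)$ commutes with $R$, so \eqref{eq:T} gives
\[
\|e^{itH(r)}T_\lambda e^{-itH(r)} - T_\lambda\| \leq \eps \qquad (t \in [0,1],\ \lambda \in \Lambda_n).
\]
Thus hypothesis (1) of Proposition \ref{Prop:rigid-path} holds for the model of Lemma \ref{Lemma:gap}. Hypothesis (2) holds with $x = \Pi(x_B)$. We conclude that $\|h(s_0)\| \geq 2^{n-2}$, a contradiction.
\end{proof}

The same flow shows that the conclusion of Theorem \ref{Thm:Z} cannot be strengthened to convergence of the generators on a core.

\begin{Thm}
\label{Thm:core}
Let $(A,\alpha)$ be as above, let $E$ be any nonzero unital $C^*$-algebra, and let $\delta$ be the generator of the flow $\alpha \otimes \id$ on $A \otimes E$. There is no net $(h_j)$ of self-adjoint elements such that $i[h_j,y] \to \delta(y)$ for all $y$ in a core for $\delta$. In particular, this holds for the flow $\alpha \otimes \id$ on the simple $C^*$-algebra $A \otimes \Zh$, which is asymptotically inner.
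\end{Thm}

\begin{proof}
Let $\eps$ be given by Proposition \ref{Prop:rigid-core} for $\gamma = 1 - \sqrt3/2$, and suppose that such a net and core exist. Approximate each $x \otimes 1$, for $x \in F_0$, in the graph norm by an element $y_x$ of the core. Taking $h = h_j$ for large $j$, we can arrange that
\[
\|y_x - x \otimes 1\| < \eps, \qquad \|\delta(y_x) - id_xy_x\| < \eps, \qquad \|[h,y_x] - d_xy_x\| < \eps .
\]
Those inequalities persist under small changes of $h$ in norm and of $y_x$ in the graph norm. The subspace $\bigcup_l D(\delta) \cap (A_l \otimes E)$ is dense and invariant under the flow, so it is a core (\cite[Corollary 3.1.7]{BR}). We may therefore assume that $h$ and the elements $y_x$ lie in $A_l \otimes E$ for some $l$.

Represent $E$ unitally on a Hilbert space $\Kh$, and let $n$ be arbitrary. Tensoring the model of Lemma \ref{Lemma:gap} with $\Kh$ gives a model with the same gap. Write $\Pi$ also for the corresponding representation of $A_l \otimes E$. The operators
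\[
a' = \Pi(y_a), \qquad c' = \Pi(y_c), \qquad T'_\lambda = \frac12\re\sum_{g \in S} \Pi(y_{u_g})(R(\rho_\lambda(g)) \otimes 1)
\]
form an $\eps$-perturbation of this model. Both $\Pi(h)$ and $L \otimes 1$ commute with $R \otimes 1$, and $i[L \otimes 1,\Pi(y_x)] = \Pi(\delta(y_x))$. Hence both are $\eps$-compatible with the perturbation. Proposition \ref{Prop:rigid-core} gives $\|h\| \geq 2^{n-2}$ for every $n$, which is impossible. The last assertion follows from Theorem \ref{Thm:Z}.
\end{proof}

\begin{Question}
Is every approximately inner flow on a separable nuclear $C^*$-algebra asymptotically inner? On a UHF algebra, can the approximating Hamiltonians always be chosen so that the generators converge on a core?
\end{Question}

\section{The lifting problem}
\label{sec:lifting}

Finally, we show that the hypothesis of $\Zh$-stability cannot be dropped from Corollary \ref{Cor:lift}. We use finite dimensional labels, so that any lift is automatically inner on the relevant fibers. The spectral gap comes from property (T), in the manner of \cite{Wassermann}.

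Let $\Gamma = SL_3(\Z)$, and let $S$ be a finite generating set. Since $\Gamma$ has property (T) (see \cite{BHV}), there is $\gamma > 0$ such that, in any unitary representation, the operator $|S|^{-1}\re\sum_{g \in S} g$ is at most $1-\gamma$ on the orthogonal complement of the invariant vectors. We need the following well known fact.

\begin{Lemma}
\label{Lemma:irreps}
For every prime $p$, the group $\Gamma$ has at least $p-2$ pairwise inequivalent irreducible unitary representations of dimension $p^2+p+1$.
\end{Lemma}

\begin{proof}
The group $\Gamma$ surjects onto $SL_3(\Z/p)$, which acts on $\Omega = (\Z/p)^3 \setminus \{0\}$. There are $p$ orbits on $\Omega \times \Omega$, namely $p-1$ orbits of proportional pairs and one orbit of independent pairs. So the commutant of the representation on $\ell^2(\Omega)$ has dimension $p$. Decomposing under the action of the scalars splits $\ell^2(\Omega)$ into $p-1$ subrepresentations of dimension $p^2+p+1$. One of them contains the constants, and is reducible. Counting intertwiners shows that the other $p-2$ are irreducible and pairwise inequivalent.
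\end{proof}

\begin{Thm}
\label{Thm:lifting}
There exist a separable unital $C^*$-algebra $E$, a quotient $A_0$ of $E$, and a periodic approximately inner flow on $A_0$ which is not induced by any flow on $E$.
\end{Thm}

\begin{proof}
By Lemma \ref{Lemma:irreps}, for each $n$ we can choose a matrix algebra $D_n$ and pairwise inequivalent irreducible representations $\rho_\lambda \colon \Gamma \to U(D_n)$, for $\lambda \in \Lambda_n$. Form $(A_0,\beta)$ as in \eqref{eq:A0}, with $D' = \C 1$. The flow $\beta$ is periodic and approximately inner by Lemma \ref{Lemma:AI}. The unit $z_n$ of the $n$-th coordinate belongs to $\Fh_{n+1}$, and $z_nA_0 = M_{V_n} \otimes D_n$ by irreducibility.

Let $M_{V_n} \otimes D_n$ act by left multiplication on $\Hh = \ell^2(V_n) \otimes L^2(D_n,\mathrm{tr})$, and identify $\xi_v$ with $\xi_v \otimes 1$. Let $R_\lambda(g)$ be right multiplication by $\rho_\lambda(g)^*$, and set
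\[
T_\lambda = |S|^{-1}\re\sum_{g \in S}\pi_n(u_g)R_\lambda(g).
\]
By Schur's lemma, the space of invariant vectors of $g \mapsto \pi_n(u_g)R_\lambda(g)$ is exactly $\ell^2(\lambda)$. So $\pi_n(a)$, $\pi_n(c)$ and the operators $T_\lambda$ form a model of $V_n$ with $\Kh = \C$ and gap $\gamma$. Let $\eps$ be given by Proposition \ref{Prop:rigid-path}.

We now define $E$. Let $w = (w_n \otimes 1)_n \in \prod_n M_{V_n} \otimes D_n$, where $w_n$ is the matrix unit which maps the first vertex of $V_n$ to the last one. Enumerate the rationals in $(0,1)$ as $r_1,r_2,\ldots$, and consider the compact space
\[
X = \big([0,1] \times \{0\}\big) \cup \bigcup_{j \geq 1} \big(\{r_j\} \times [0,1/j]\big) \subset \R^2 .
\]
Identify $[0,1]$ with $[0,1] \times \{0\}$. The points $r_j$ are exactly those whose removal leaves three components. They thus form a countable set which is invariant under all homeomorphisms. Orbits of a flow are connected, so any flow on $X$ fixes each $r_j$, and hence fixes $[0,1]$ pointwise. Set
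\[
E = \{f \in C(X,C^*(A_0,w)) \mid f(0) \in A_0\}.
\]
Evaluation at $0$ maps $E$ onto $A_0$. We view $A_0$ inside $E$ as the constant functions.

Suppose that $\tilde\beta$ is a flow on $E$ with $\tilde\beta_t(f)(0) = \beta_t(f(0))$ for all $f$ and $t$. Distinct central projections are at distance $1$, so $\tilde\beta$ fixes each $z_n$. It therefore restricts to a flow on $z_nE = C(X,M_{V_n} \otimes D_n)$. The induced flow on $X$ fixes $[0,1]$ pointwise. Consequently, for each $r \in [0,1]$ there is a unique self-adjoint element $H_n(r) \in M_{V_n} \otimes D_n$ of trace zero such that
\[
\pi_n(\tilde\beta_t(f)(r)) = e^{itH_n(r)}\pi_n(f(r))e^{-itH_n(r)} \qquad (f \in E,\ t \in \R).
\]
Here $\pi_n$ also denotes the coordinate map on $C^*(A_0,w)$. Those flows on a fixed matrix algebra depend continuously on $r$, uniformly for $t$ in compact sets, so $r \mapsto H_n(r)$ is continuous. Also, $H_n(0)$ differs from $K_n \otimes 1$ by a scalar.

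By continuity there is $r_0 \in (0,1]$ such that $\|\tilde\beta_t(x)(r) - \beta_t(x)\| \leq \eps$ for all $r \in [0,r_0]$, all $t \in [0,1]$, and all $x \in \{a,c\} \cup \{u_g \mid g \in S\}$. Note that $r_0$ does not depend on $n$. The operators $H_n(r)$ commute with right multiplications, so the path $(H_n(r))_{r \in [0,r_0]}$ satisfies hypothesis (1) of Proposition \ref{Prop:rigid-path}. It satisfies hypothesis (2) with $x = e_{B_+,B_-} \otimes 1$. For $n \geq 3$, let $\mu_\pm$ be the numbers which the proposition provides, and set
\[
t_n = \frac{\pi}{\mu_+ - \mu_-} \leq 2^{1-n}\pi < 1, \qquad U = e^{it_nH_n(r_0)}.
\]
Then $\langle \pi_n(w)\xi_-,\xi_+ \rangle = 1$, whereas $\langle U\pi_n(w)U^*\xi_-,\xi_+ \rangle$ is within $1/5$ of $e^{it_n(\mu_+ - \mu_-)} = -1$. Choose $f \in E$ with $f(r_0) = w$. Then $\|\tilde\beta_{t_n}(f) - f\| \geq 9/5$ for all $n \geq 3$. Since $t_n \to 0$, this contradicts the continuity of $\tilde\beta$.
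\end{proof}

\begin{Question}
Does every approximately inner flow on a simple quotient of a separable $C^*$-algebra lift? By Corollary \ref{Cor:lift}, a counterexample could not be $\Zh$-stable.
\end{Question}

\end{document}
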